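\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=22mm]{geometry}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Nonlocal Alexandrov Theorem without smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a measurable set of finite volume which is a volume-constrained critical point of the fractional perimeter is a ball. This is the nonlocal counterpart of a theorem of Delgadino and Maggi. Open critical sets are shown to be unions of balls for a class of kernels that includes all integrable radial monotone ones. For a general radial monotone kernel we lower the boundary regularity in the theorem of Cygan and Grzywny to Lipschitz, and we describe the disconnected solutions. In place of moving planes we use an inequality of Heintze--Karcher type, which requires no regularity of the boundary.
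\end{abstract}

\maketitle

\section{Introduction}
We study sets of constant nonlocal mean curvature whose boundaries are not known in advance to be smooth. Let $d\geq2$ and let $j\geq0$ be a radial, radially non-increasing kernel on $\R^d$. We assume throughout that
\begin{gather}
\int_{\R^d}(1\wedge|x|)\,j(x)\ud x<\infty,\label{levy}\\
\lim_{r\downarrow0}j(r)>j(\rho),\quad\rho>0.\label{zero}
\end{gather}
The associated perimeter and mean curvature are
\[
P_j(E)=\int_E\int_{E^c}j(x-y)\ud y\ud x,\qquad
H_j(x,E)=\lim_{r\downarrow0}\int_{B_r(x)^c}(\chi_{E^c}-\chi_E)(y)\,j(x-y)\ud y.
\]
The limit exists in $[-\infty,\infty]$ if $x$ lies on the boundary of a ball contained in $E$ or in $E^c$. We call such a ball an interior, respectively exterior, \emph{tangent ball}. An open set $E$ is always enlarged by a null set so that
\begin{equation}\label{norm}
|B_r(x)\setminus E|>0,\quad x\notin E,\ r>0.
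\end{equation}
We call $E$ a \emph{separated union of balls} if its connected components are balls and, for any two distinct components $B$ and $B'$, the kernel is constant on the interval $\{|x-y|:x\in B,\ y\in B'\}$. Such a set is a single ball if it is connected, or if $j$ is strictly decreasing.

Our first result concerns the pointwise equation.

\begin{theorem}\label{thm:point}
Let $0<|E|<\infty$ and $\lambda\in\R$. Suppose that one of the following holds.
\begin{itemize}
\item[(a)] $E$ is a bounded open set with Lipschitz boundary, and $H_j(x,E)=\lambda$ at each $x\in\partial E$ that admits an interior or an exterior tangent ball.
\item[(b)] $E$ is measurable, $j\in BV(\R^d)$, and $H_j(x,E)=\lambda$ at each $x$ such that $0<|E\cap B_r(x)|<|B_r|$ for all $r>0$.
\end{itemize}
Then, up to a null set, $E$ is a separated union of balls.
\end{theorem}

For singular kernels and rough sets the equation is understood in the weak sense. A measurable set with $0<|E|<\infty$ and $P_j(E)<\infty$ is \emph{critical} if, for some $\lambda\in\R$,
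\begin{equation}\label{crit}
\delta P_j(E)[X]:=\frac{\mathrm d}{\mathrm dt}\Big|_{t=0}P_j\big((\mathrm{id}+tX)(E)\big)=\lambda\int_E\dv X\ud x,\quad X\in C_c^\infty(\R^d;\R^d).
\end{equation}
This is the Lagrange multiplier form of stationarity under volume-preserving deformations. Let $\gamma_t(x)=(2\pi t)^{-d/2}e^{-|x|^2/2t}$. We shall consider kernels of the form
\begin{equation}\label{class}
j=\int_0^1\gamma_t\,\mu(t)\ud t+j_1,\qquad 0\leq\mu(t)\leq C_0(T/t)^{1+s/2}\mu(T)<\infty,\quad0<t\leq T\leq1,
\end{equation}
where $s\in(0,1)$ and $j_1$ is a difference of two integrable, radial, non-increasing functions. Every integrable $j$ is of this form, with $\mu=0$. So are $|x|^{-d-s}$, its truncated and exponentially tempered versions, and the logarithmic kernel $|x|^{-d}\chi_{B_1}$. The main result of the article is the following.

\begin{theorem}\label{thm:crit}\leavevmode
\begin{itemize}
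\item[(a)] If $j(x)=|x|^{-d-s}$ with $s\in(0,1)$, then every measurable critical set is a ball, up to a null set.
\item[(b)] If $j$ satisfies \eqref{class}, then every open critical set is a separated union of balls.
\end{itemize}
\end{theorem}

Behind both theorems is the next inequality, which needs neither \eqref{class} nor any regularity of $\partial E$. Its local model is $(d-1)\operatorname{Per}(E)\geq\lambda d|E|$ for sets of mean curvature at least $\lambda$.

\begin{theorem}\label{thm:HK}
Let $E\neq\emptyset$ be open, with $|E|+P_j(E)<\infty$. Suppose that $H_j(x,E)\geq\lambda$ at each $x\in\partial E$ that admits an interior tangent ball. Then
\begin{equation}\label{HK}
\frac{\mathrm d}{\mathrm dt}\Big|_{t=1}P_j(tE)\geq\lambda d|E|.
\end{equation}
If equality holds, then $E$ is a separated union of balls.
\end{theorem}

Condition \eqref{zero} cannot be dropped from the rigidity statements, by \cite[Proposition 4]{CG}. If $j$ is strictly decreasing as long as it is positive, then the balls in Theorems \ref{thm:point} and \ref{thm:crit} do not interact, and so have equal radii. In general the radii may differ, see Proposition \ref{prop:ex}. Equal radii are asserted in a remark following \cite[Theorem 1]{CG} and in the arXiv version of \cite[Theorem 1]{BF2}. That part of those statements needs an additional assumption when $j$ has a plateau at a positive level.

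We do not know whether Theorem \ref{thm:crit}(b) is true without \eqref{class}, or for all measurable sets. By Theorem \ref{thm:HK}, what is missing is only the openness of critical sets and the inequality $H_j\geq\lambda$ at their interior tangent balls.

The first nonlocal versions of the Alexandrov Theorem \cite{Al} were found for the fractional kernel in \cite{CFSW} and \cite{CFMN}; the latter covers bounded $C^{1,\alpha}$ sets with $\alpha>s$. Differentiable integrable kernels were treated in \cite{BFR}. Bucur and Fragal\`a \cite{BF1,BF2} allowed measurable sets, under a nondegeneracy condition on $E$ and an improved integrability condition on $j$. Given \eqref{levy}, the latter amounts to $j\in BV$, so Theorem \ref{thm:point}(b) removes nondegeneracy for the kernels considered here. The closest earlier result is due to Cygan and Grzywny \cite{CG}, who identified condition \eqref{zero}. They considered bounded connected sets of class $C^{1+\beta}$, where $\beta\in(0,2]$ and $\int_{B_1}|x|^{\beta-1}j(x)\ud x<\infty$. Under \eqref{levy} alone, their theorem thus asks for a $C^{2,1}$ boundary. It is contained in Theorem \ref{thm:point}(a).

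The motivation for Theorem \ref{thm:crit} is the theorem of Delgadino and Maggi \cite{DM}, by which volume-constrained critical points of the classical perimeter are finite unions of equal balls. We are not aware of an earlier counterpart for the fractional perimeter. Its minimizers solve the curvature equation in the viscosity sense \cite{CRS}, but that argument uses competitors which are not available for critical sets. Critical sets were studied in \cite{MSW}, from which we take one result, and the regularity of stationary nonlocal minimal surfaces near flat points was recently obtained in \cite{WW}.

The rigidity proofs in \cite{CFSW,CFMN,BFR,BF1,BF2,CG} all use moving planes. We follow instead the scheme of \cite{MR,DM}, where a Heintze--Karcher inequality is compared with the first variation under dilations. To obtain \eqref{HK} we split the field $(x\cdot e)e$ at the midpoints of the chords of $E$. The remainder is a derivative along continuous Steiner symmetrization \cite{Br}, and its sign comes from the one-dimensional computation used in \cite{CHVY,GPSY,DV}. The passage to rough sets combines calibration by a foliation, as in \cite{Ca}, with an estimate in the spirit of the nonlocal ABP lemma of \cite{CS}. The second ingredient is a maximum principle for critical sets, a nonlocal relative of \cite{SW}. We prove it by means of the triangle inequality and an explicit coupling of three Gaussian points.

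\section{First variation formula}
As in \cite{CG}, we take $j$ right-continuous and write $j(r)=\nu((r,\infty))$. Then \eqref{levy} means that $\int(1\wedge r)r^d\,\nu(\mathrm dr)<\infty$, and \eqref{zero} means that $\supp\nu$ contains arbitrarily small positive numbers. The subscript $r$ refers to the kernel $\chi_{B_r}$. With $g_E(z)=|E\setminus(E-z)|$ we have
\[
P_r(E)=\int_{B_r}g_E(z)\ud z,\qquad H_r(x,E)=|B_r(x)\setminus E|-|B_r(x)\cap E|,
\]
and $P_j=\int P_r\,\nu(\mathrm dr)$. If $B\subset E$ is a ball of radius $\rho$ and $x\in\partial B$, then
\begin{equation}\label{ball}
H_r(x,E)\leq H_r(x,B)\leq Cr^d(1\wedge r/\rho).
\end{equation}
In this case $H_j(x,E)=\int H_r(x,E)\,\nu(\mathrm dr)$, since both sides equal $H_j(x,B)-2\int_{E\setminus B}j(x-y)\ud y$. Exterior balls give the opposite bounds. Surface measure is denoted by $\sigma$.

The function $H_r(\cdot,E)$ is Lipschitz, and its gradient is $-\frac2r\int_{\partial B_r}\chi_E(x+z)z\,\sigma(\mathrm dz)$ almost everywhere. Exchanging $x$ and $x+z$ we obtain, for bounded $E$, bounded $\varphi$ and a unit vector $e$,
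\begin{equation}\label{sym}
\int_E\varphi\,\partial_eH_r(x,E)\ud x=\int_{\partial B_r}\int_{E\cap(E-z)}\big(\varphi(x+z)-\varphi(x)\big)\frac{z\cdot e}{r}\ud x\,\sigma(\mathrm dz).
\end{equation}

\begin{lemma}\label{lem:var}
Let $|E|+P_j(E)<\infty$, and let $X$ be a $C^1$ field with bounded derivative. Put $W(x,y)=(X(y)-X(x))\cdot(y-x)/|y-x|$. Then $\delta P_j(E)[X]=\int\delta P_r(E)[X]\,\nu(\mathrm dr)$, where
\begin{equation}\label{var1}
\delta P_r(E)[X]=\int_E\Big(\int_{B_r(x)\setminus E}(\dv X(x)+\dv X(y))\ud y-\int_{\partial B_r(x)\setminus E}W(x,y)\,\sigma(\mathrm dy)\Big)\ud x
\end{equation}
and $|\delta P_r(E)[X]|\leq C\|DX\|_\infty P_r(E)$. Moreover,
\begin{equation}\label{var2}
\delta P_r(E)[X]=\int_FH_r(x,F)\dv X(x)\ud x+\int_F\int_{\partial B_r(x)\cap F}W(x,y)\,\sigma(\mathrm dy)\ud x
\end{equation}
for $F=E$, and also for $F=E^c$ if $DX$ is integrable. If $E$ is bounded, then
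\begin{equation}\label{var3}
\delta P_r(E)[X]=\int_E\dv\big(H_r(\cdot,E)X\big)\ud x.
\end{equation}
\end{lemma}

\begin{proof}
The function $g_E$ is subadditive. For $|z|\leq r$ we average $g_E(z)\leq g_E(w)+g_E(z-w)$ over $w\in B_{r/2}(z/2)$. Together with $g_E(2z)\leq2g_E(z)$, this gives $g_E\leq Cr^{-d}P_r(E)$ on $B_{2r}$, and so the bound for \eqref{var1}.

Let $\Phi_t=\mathrm{id}+tX$ and $J_t=\det D\Phi_t$. Then $P_r(\Phi_t(E))$ is the integral of $J_t(x)J_t(y)$ over those $(x,y)\in E\times E^c$ for which $|\Phi_t(x)-\Phi_t(y)|<r$. For small $t$, the last condition defines a set of points $y$ which is star-shaped about $x$. Its radius in the direction $\omega$ is $r-tW(x,x+r\omega)+o(t)$, and differs from $r$ by at most $C|t|r$. Continuity of translations in $L^1$ now yields \eqref{var1}. The bound on $g_E$ yields $|P_r(\Phi_t(E))-P_r(E)|\leq C|t|P_r(E)$, so we may differentiate under the integral in $\nu$.

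The right side of \eqref{var1} is symmetric in $E$ and $E^c$. Formula \eqref{var2} follows from it, because $\int_{B_r(x)}\dv X\ud y=\int_{\partial B_r(x)}W(x,y)\,\sigma(\mathrm dy)$. Finally, \eqref{var2} and \eqref{sym} give \eqref{var3}.
\end{proof}

By cutting off, mollifying and dominated convergence, \eqref{crit} extends to all fields allowed in Lemma \ref{lem:var}. The field $X(x)=x$ shows that critical sets give equality in \eqref{HK}.

Fix a unit vector $e$. For $X(x)=(x\cdot e)e$, formula \eqref{var1} becomes
\begin{equation}\label{Vr}
V_r^e(E):=\delta P_r(E)[X]=2P_r(E)-\frac1r\int_{\partial B_r}g_E(z)(z\cdot e)^2\,\sigma(\mathrm dz).
\end{equation}
Let $E$ be open, with $|E|<\infty$. A \emph{chord} over $x'\in e^\perp$ is a connected component $I$ of $E\cap(x'+\R e)$. For almost every $x'$ all chords are bounded. We denote by $a_I$ and $b_I$ the lower and the upper endpoint of $I$, by $m_I$ the $e$-coordinate of its midpoint, and by $|I|$ its length. Set
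\begin{equation}\label{Dr}
D_r^e(E)=\iint_{|x'-y'|<r}\sum_{I,J}(m_J-m_I)\big(|J\cap B_r(b_I)|-|J\cap B_r(a_I)|\big)\ud x'\ud y',
\end{equation}
where $I$ and $J$ run over the chords over $x'$ and $y'$. We write $V^e$ and $D^e$ for the integrals of $V_r^e$ and $D_r^e$ against $\nu$.

\begin{lemma}\label{lem:chord}
Each term in \eqref{Dr} is non-negative, and it vanishes only if $|J\cap B_r(b_I)|=|J\cap B_r(a_I)|$. If $E$ is open and bounded, then
\begin{equation}\label{chord}
V_r^e(E)=\int_{e^\perp}\sum_I\frac{|I|}2\big(H_r(a_I,E)+H_r(b_I,E)\big)\ud x'+D_r^e(E).
\end{equation}
\end{lemma}

\begin{proof}
We view $I$ and $J$ as intervals of $\R$ and put $h=(r^2-|x'-y'|^2)^{1/2}$. Then
\begin{equation}\label{shift}
|J\cap B_r(b_I)|-|J\cap B_r(a_I)|=|J\cap(I+h)|-|J\cap(I-h)|.
\end{equation}
The length $|J\cap(I+u)|$ depends only on $|u-(m_J-m_I)|$ and is non-increasing in this quantity. This proves the first claim.

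Write $H=H_r(\cdot,E)$. By \eqref{var3}, $V_r^e(E)$ is the integral over $e^\perp$ of
\[
\sum_I\big[(x\cdot e)H(x)\big]_{a_I}^{b_I}=\sum_I\frac{|I|}2\big(H(a_I)+H(b_I)\big)+\sum_Im_I\big(H(b_I)-H(a_I)\big).
\]
The last sum integrates to $\int_Em\,\partial_eH\ud x$, where $m=m_I$ on $I$. We apply \eqref{sym} with $\varphi=m$. On each hemisphere, $r^{-1}|z\cdot e|\,\sigma(\mathrm dz)$ projects to Lebesgue measure on $e^\perp$. By \eqref{shift} the result is $D_r^e(E)$.
\end{proof}

\section{Heintze--Karcher type inequality}
In this section we prove Theorem \ref{thm:HK}. Let $E$ be open, with $|E|<\infty$. We put $\varrho(x)=\operatorname{dist}(x,E^c)$ and $E_t=\{\varrho>t\}$. The sets $E_t$ are bounded for $t>0$. Almost every $x\in E$ has a unique nearest point $\pi(x)\in\partial E$. The first lemma will justify a change in the order of integration.

\begin{lemma}\label{lem:ABP}
There is $C=C(d)$ such that $\int_EH_r(\pi(x),E)^+\ud x\leq CP_r(E)$ for all $r>0$.
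\end{lemma}

\begin{proof}
By scaling, let $r=1$, and write $H=H_1(\cdot,E)$. Tile $\R^d$ by cubes $Q$ of diameter $1/4$, and let $Q^*$ be the concentric ball of radius $4$. Suppose that $S_Q=\{x\in E:\pi(x)\in Q,\ H(\pi(x))>0\}$ is non-empty. Then $|Q^*\setminus E|\geq|B_1|/2$. Splitting the segment $[x,y]$ into eight equal parts, we get
\[
|Q^*\cap E|\leq C\iint_{Q^*\times Q^*}|\chi_E(x)-\chi_E(y)|\ud x\ud y\leq C\iint_{\substack{Q^*\times Q^*\\|x-y|<1}}|\chi_E(x)-\chi_E(y)|\ud x\ud y.
\]
The balls $Q^*$ have bounded overlap, so it suffices to show that $\int_{S_Q}H(\pi(x))\ud x\leq C|Q^*\cap E|$. The points of $S_Q$ with $\varrho\leq2$ lie in $Q^*\cap E$, and $H\leq|B_1|$. If there are other points, then $Q^*\cap E$ contains a unit ball. It thus remains to bound their contribution by a constant.

Choose $x^*\in S_Q$ such that $T=\varrho(x^*)>2$ and $\varrho\leq2T$ on $S_Q$. Take coordinates in which $\pi(x^*)=0$ and $x^*=-Te_d$. The ball $B_T(x^*)\subset E$ fills $B_2\cap\{y_d<0\}$ up to measure $C/T$. Since $H(0)>0$, it follows that
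\begin{equation}\label{flat}
|B_1\cap E\cap\{y_d>0\}|\leq C_1/T.
\end{equation}
Let $x\in S_Q$ with $t=\varrho(x)>2$, and put $p=\pi(x)$ and $n=(p-x)/t$. We have $|p|\leq1/4$ and $p\notin B_T(x^*)$, so $p_d\geq-1/(32T)$. Comparison with $B_T(x^*)$ gives $H(p)\leq C(p_d^++1/T)$. The points
\begin{equation}\label{pts}
y=p+v-un,\qquad v\perp n,\quad|v|<1/4,\quad|v|^2/t<u<1/4,
\end{equation}
belong to $B_t(x)\cap B_1\subset E\cap B_1$. We use them twice.

First, let $\kappa=(1-n_d^2)^{1/2}$, which is the length of the projection of $e_d$ onto $n^\perp$. If $\kappa>16/t$, then the points \eqref{pts} with $v_d>\kappa/8$ and $1/t<u<\kappa/16$ satisfy $y_d>0$. They fill a set of measure $c(\kappa/16-1/t)$, so \eqref{flat} gives $\kappa\leq C/t$. Hence $x=p-tn$ lies within a distance $C$ of the $e_d$-axis.

Second, for $\rho\leq1/4$, the points \eqref{pts} with $|v|<\rho$, $v_d\geq0$ and $\rho^2/t<u<2\rho^2/t$ fill a set of measure at least $c\rho^{d+1}/t$. They satisfy $y_d\geq p_d-2\rho^2/t$. Let $\rho=K(t/T)^{1/(d+1)}$, where $cK^{d+1}>C_1$. If $\rho\leq1/4$, then \eqref{flat} forces $p_d\leq2\rho^2/t$. If $\rho>1/4$, then $t$ is comparable to $T$, and $H(p)\leq C/t$ by \eqref{ball}. In both cases
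\[
H(p)\leq Ct^{-1}(t/T)^{2/(d+1)}.
\]
As $\big||x|-t\big|\leq1/4$, the contribution in question is at most $C\int_1^{3T}t^{-1}(t/T)^{2/(d+1)}\ud t\leq C$.
\end{proof}

The next statement settles the case of equality.

\begin{proposition}\label{prop:rigid}
If $D^e(E)=0$ for every unit vector $e$, then $E$ is a separated union of balls.
\end{proposition}

\begin{proof}
By Fatou's lemma, $D_r^e(E)$ is lower semicontinuous in $r$. It therefore vanishes for every positive $r\in\supp\nu$, and we only use such $r$. For $a\neq b$, let $\mathcal R_{ab}$ be the reflection that exchanges $a$ and $b$. We call $(a,b)$ an \emph{$r$-pair} if $a,b\notin E$ and
\begin{equation}\label{pair}
[y,\mathcal R_{ab}y]\subset E\quad\text{for all }y\in E\cap B_r(b).
\end{equation}
Equivalently, $E$ contains the convex hull of $U\cup\mathcal R_{ab}U$ for each ball $U\subset E\cap B_r(b)$. Hence a limit $(a,b)$ of $r$-pairs, with $a\neq b$, is an $r$-pair.

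\smallskip
\textit{Step 1.} Fix $e$. On almost every line parallel to $e$, each chord $I$ with $|I|>2r$ gives an $r$-pair $(a_I,b_I)$. Indeed, by Lemma \ref{lem:chord}, on almost every other line each chord $J$ meets the disjoint balls $B_r(a_I)$ and $B_r(b_I)$ in segments of equal length. If these are non-empty, then they are mirror images of each other, because $J$ is an interval. Thus the convex hulls above lie in $E$ up to null sets, and by \eqref{norm} they lie in $E$.

\smallskip
\textit{Step 2.} Let $B\subset E$ be a ball of radius $\rho$, tangent at $p\in\partial E$, with outer normal $n$ at $p$. For a unit vector $\omega$ with $\omega\cdot n>0$, let $a(\omega)=p-\ell(\omega)\omega$ be the first point of $E^c$ on the open ray from $p$ in the direction $-\omega$. We claim that $a(\omega)$ exists, that it depends continuously on $\omega$, and that $(a(\omega),p)$ is an $r$-pair whenever $r<\rho\,\omega\cdot n$.

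By \eqref{norm}, there are lines as in Step 1, parallel to $\omega$, which meet $E^c$ arbitrarily close to $p$. Their chords through $B$ give $r$-pairs $(a_k,b_k)$ with $b_k\to p$ and $|a_k-b_k|>2r$. The lengths $|a_k-b_k|$ are bounded, by \eqref{pair} applied to a fixed ball in $B\cap B_{r/2}(p)$ and since $|E|<\infty$. A subsequence therefore converges to an $r$-pair $(a,p)$. Applying \eqref{pair} to $y=p-u\omega$ with small $u>0$, we see that the open segment from $a$ to $p$ lies in $E$. So $a=a(\omega)$. The same compactness argument, applied to $(a(\omega_k),p)$ with $\omega_k\to\omega$, proves continuity.

\smallskip
\textit{Step 3.} Put $N(\omega)=n-2(n\cdot\omega)\omega$. By \eqref{pair}, the ball of radius $\rho$ centred at $a(\omega)-\rho N(\omega)$ is contained in $E$ near $a(\omega)$. For $\omega'$ close to $\omega$, write $a,a',\ell,\ell',N,N'$ for the corresponding objects. Since $a,a'\notin E$,
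\[
2\rho N\cdot(a'-a)\geq-|a'-a|^2,\qquad2\rho N'\cdot(a-a')\geq-|a'-a|^2.
\]
Also $|N-N'|\leq C|\omega-\omega'|\leq C|a-a'|$, and hence $|N\cdot(a'-a)|\leq C|a'-a|^2$. On the other hand, $N\cdot(a'-a)=(\ell'-\ell)\,n\cdot\omega+O(|\omega'-\omega|)$. It follows that $|a'-a|\leq C|\omega'-\omega|$.

The gradient of $f(x)=(p-x)\cdot n/|p-x|^2$ at $a$ is parallel to $N$. Therefore $|f(a')-f(a)|\leq C|\omega'-\omega|^2$, and $f(a(\omega))=\omega\cdot n/\ell(\omega)$ is constant on the hemisphere. This means that the open segments from $p$ to $a(\omega)$ fill a ball, which contains $B$, lies in $E$ and has its boundary in $E^c$. That ball is a component of $E$. Each point of $E$ is the centre of an interior tangent ball, so all components are balls.

\smallskip
\textit{Step 4.} Let $B\neq B'$ be components, and let $e$ point from the centre of $B$ to that of $B'$. For chords $I\subset B$ and $J\subset B'$ we have $m_J>m_I$, and $J\cap(I-h)=\emptyset$ in \eqref{shift}. If $|x-y|=r$ for some $x\in B$ and $y\in B'$, then $|J\cap(I+h)|>0$ for an open set of pairs $(x',y')$, which contradicts $D_r^e(E)=0$. So no such distance belongs to $\supp\nu$.
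\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HK}]
Let $x\in E$ and $t=\varrho(x)$, and let $p\in\partial E$ be any point nearest to $x$. Then $B_t(x)\subset E$, $B_t(p)\cap E_t=\emptyset$ and $E_t-x\subset E-p$. Consequently
\begin{equation}\label{par}
H_r(x,E_t)\geq H_r(p,E),\qquad H_r(x,E_t)\geq-Cr^d(1\wedge r/t),\qquad\int H_r(p,E)\,\nu(\mathrm dr)\geq\lambda.
\end{equation}
Since $|\nabla\varrho|=1$ almost everywhere in $E$, the level sets of $\varrho$ in $E$ are null. We order the pairs $(x,y)\in E\times E$ according to $\varrho$ and obtain
\[
P_r(E)-P_r(E_\eps)=\int_{E\setminus E_\eps}\big(|B_r|-2|B_r(x)\cap E_{\varrho(x)}|\big)\ud x\geq\int_{E\setminus E_\eps}H_r(\pi(x),E)\ud x.
\]
By Lemma \ref{lem:ABP}, the positive part of the last integrand is integrable against $\mathrm dx\,\nu(\mathrm dr)$. We may thus integrate in $r$ first, which gives
\begin{equation}\label{calib}
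P_j(E_\eps)\leq P_j(E)-\lambda|E\setminus E_\eps|.
\end{equation}

Next we integrate \eqref{chord}, written for $E_\eps$, against $\nu$. The endpoints of its chords satisfy $\varrho=\eps$, and the weights $|I|/2$ attached to them have total mass $|E_\eps|$. The second bound in \eqref{par} allows us to apply Tonelli's theorem, and the other two yield
\[
V^e(E_\eps)\geq\lambda|E_\eps|+D^e(E_\eps).
\]
Let $\eps\downarrow0$. As $g_{E_\eps}\to g_E$, formula \eqref{Vr}, Fatou's lemma and \eqref{calib} show that $\limsup V^e(E_\eps)\leq V^e(E)$. Each chord of $E$ is an increasing limit of chords of $E_\eps$, so Fatou's lemma also gives $\liminf D^e(E_\eps)\geq D^e(E)$. Hence
\[
V^e(E)\geq\lambda|E|+D^e(E).
\]
Summing over an orthonormal basis, we obtain \eqref{HK}. In the case of equality $D^e(E)=0$ for every $e$, and Proposition \ref{prop:rigid} applies.
\end{proof}

\section{Curvature of critical sets at touching points}
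This section is devoted to the following maximum principle.

\begin{proposition}\label{prop:visc}
Assume \eqref{class}, and let $E$ be an open critical set. If $E$ has an interior tangent ball at $p\in\partial E$, then $H_j(p,E)\geq\lambda$.
\end{proposition}

We first set up the test field. After shrinking and translating the ball, we may assume that $\overline{B_R}\setminus E=\{p\}$. Let $G=E^c$ and $\chi=\chi_G$. For small $\eps>0$ put
\[
\phi(x)=e^{-|x|/\eps},\qquad\psi(x)=\eps^{-1}|x|\phi(x),\qquad X(x)=\phi(x)x,\qquad A=\int_G\psi\ud x,
\]
so that $\dv X=d\phi-\psi$. Constants may now depend on $d$, $j$ and $R$, but not on $\eps$. We have
\begin{equation}\label{conc}
\int_G\phi\ud x\leq\eps A/R,\qquad A^{-1}\psi\chi\ud x\to\delta_p\ \text{ weakly, as }\eps\downarrow0.
\end{equation}
The convergence holds because $p$ is the only point of the closed set $G$ nearest to the origin, and $G$ has positive measure near $p$ by \eqref{norm}. Observe that
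\[
2(X(x)-X(y))\cdot(x-y)=|x-y|^2(\phi(x)+\phi(y))-(|x|^2-|y|^2)(\phi(y)-\phi(x)).
\]
Hence \eqref{var2}, with $F=G$, takes the form
\begin{equation}\label{split}
\delta P_r(E)[X]=\int_G(\psi-d\phi)H_r(x,E)\ud x+T_r-Q_r,
\end{equation}
where
\begin{align*}
T_r&=r\int_G\phi(x)\,\sigma(\partial B_r(x)\cap G)\ud x\leq d|B_r|\int_G\phi\ud x,\\
Q_r&=\frac1r\int_G\int_{\partial B_r(y)\cap G\cap\{|x|>|y|\}}(|x|^2-|y|^2)(\phi(y)-\phi(x))\,\sigma(\mathrm dx)\ud y.
\end{align*}

The defect in the triangle inequality will be denoted by
\[
\Delta(y,z,x)=\tfrac12\big(|\chi(y)-\chi(z)|+|\chi(z)-\chi(x)|-|\chi(y)-\chi(x)|\big).
\]
It equals $1$ if $\chi(y)=\chi(x)\neq\chi(z)$, and $0$ otherwise.

\begin{lemma}\label{lem:gauss}
For all small $t$ there is a function $\theta_t\geq0$, independent of $\eps$, such that
\begin{equation}\label{gauss}
\delta P_{\gamma_t}(E)[X]\leq-S_t+2d\int_G\phi\,(\gamma_t*\chi_E)\ud x+C\sqrt t\,A,
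\end{equation}
where $S_t=\iiint\psi(z)\Delta(y,z,x)\theta_t(y,z,x)\ud x\ud y\ud z$. For each $\Lambda$ there is $c_\Lambda>0$ such that, for all small $r$, we have $\theta_{r^2}(y,z,x)\geq c_\Lambda r^{-2d}$ whenever
\begin{equation}\label{triple}
|z|\geq R/2,\qquad|y|+r\leq|z|\leq|x|-r,\qquad|x-z|+|y-z|\leq\Lambda r.
\end{equation}
\end{lemma}

\begin{proof}
We integrate \eqref{split} against the measure $(r/t)\gamma_t(r)\ud r$, which corresponds to $\gamma_t$. The curvature becomes $H=2\gamma_t*\chi-1=1-2\gamma_t*\chi_E$. The terms $T_r$ and $-d\int_G\phi H_r$ together contribute at most the second term in \eqref{gauss}. It remains to compare $\int_G\psi H$ with
\[
Q=\iint_{|x|>|y|}\chi(x)\chi(y)\,\frac{|x|^2-|y|^2}{t}\,\gamma_t(x-y)(\phi(y)-\phi(x))\ud x\ud y.
\]
Write $\hat z=z/|z|$ and $w=x+y$. Let
\[
q(y,z,x)=Z(|z|)^{-1}\exp\Big(-\frac{2|z|^2}{3t}|\hat z-\hat w|^2\Big),
\]
where $Z$ is chosen so that $q$ has integral one in $z$ over each sphere centred at the origin. The radial derivative of $\phi$ is $-\psi(z)/|z|$. Therefore $Q=\iiint\psi(z)\chi(x)\chi(y)\theta^1$, where
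\[
\theta^1=\frac{|x|^2-|y|^2}{t|z|}\,\gamma_t(x-y)\,q\,\chi_{\{|y|<|z|<|x|\}}.
\]
We compare $\theta^1$ with its flat model. Write $x-z=\alpha\hat z+x'$ and $y-z=-\beta\hat z+y'$, with $x',y'\perp\hat z$, and set
\[
\theta^0=\frac{2(\alpha+\beta)}t\,\gamma_t(x-y)\,\gamma'_{3t/4}\Big(\frac{x'+y'}2\Big)\chi_{\{\alpha>0,\,\beta>0\}},
\]
where $\gamma'$ is the Gaussian kernel on $\hat z^\perp$. For fixed $z$, integration in $\beta$ produces twice the one-dimensional Gaussian density in $\alpha>0$. Also, $x'=\frac12(x'+y')+\frac12(x'-y')$ is Gaussian with variance $3t/4+t/4=t$. So $\theta^0$ is a probability density in $(x,y)$, with marginals $2\gamma_t(x-z)\chi_{\{\alpha>0\}}$ and $2\gamma_t(y-z)\chi_{\{\beta>0\}}$. In particular,
\begin{equation}\label{marg}
H(z)=\iint(\chi(x)+\chi(y)-1)\,\theta^0\ud x\ud y.
\end{equation}

Let $|z|\geq R/2$ and $\ell=|x-z|+|y-z|$. Consider the region where $\ell\leq|z|/2$, $\alpha>0$ and $\beta>\ell^2/|z|$. There we have $|y|<|z|<|x|$ and
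\[
|x|^2-|y|^2\geq2|z|(\alpha+\beta)-\ell^2,\qquad|z|^2|\hat z-\hat w|^2\leq\tfrac14|x'+y'|^2+C\ell^3.
\]
Laplace's method gives $Z(|z|)\leq(1+C\sqrt t)(3\pi t/2)^{(d-1)/2}$. In this region, then,
\begin{equation}\label{compare}
\theta^1\geq\theta^0\Big(1-C\frac{\ell^2}{\alpha+\beta}-C\frac{\ell^3}t-C\sqrt t\Big).
\end{equation}
Everywhere $\theta^0\leq Ct^{-d-1/2}|\alpha+\beta|e^{-c\ell^2/t}$. So the complement of the region has $\theta^0$-mass $O(\sqrt t)$, and $\theta_t=\theta^0\wedge\theta^1$ satisfies $\iint(\theta^0-\theta_t)\ud x\ud y\leq C\sqrt t$. If $t=r^2$ is small and \eqref{triple} holds, then $\alpha>0$ and $\beta\geq r$. In this case \eqref{compare} gives $\theta_t\geq\theta^0/2\geq c_\Lambda r^{-2d}$.

Finally, $\chi(z)(\chi(x)+\chi(y)-1)-\chi(x)\chi(y)=-\Delta(y,z,x)$. We use $\theta_t\leq\theta^1$ in $Q$, and we replace $\theta^0$ by $\theta_t$ in \eqref{marg}. This yields $\int_G\psi H-Q\leq-S_t+C\sqrt t\,A$.
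\end{proof}

We now show that the second term in \eqref{gauss} can be absorbed by the first. Here the scaling condition in \eqref{class} is used.

\begin{lemma}\label{lem:absorb}
For all small $\eps$,
\[
\int_0^1\int_G\phi\,(\gamma_t*\chi_E)\ud x\,\mu(t)\ud t\leq C\eps\int_0^{\eps^2}S_t\,\mu(t)\ud t+C\eps^{1-s}A.
\]
\end{lemma}

\begin{proof}
Let $f(r)=|B_r|^{-1}\int_G\phi(z)|B_r(z)\cap E|\ud z$. Clearly $f\leq\int_G\phi$. At points within distance $\eps$ of each other, the values of $\phi$ differ by a factor at most $3$. Hence
\begin{equation}\label{two}
\frac1{|B_r|}\iint_{|x-y|<r}\phi(x)|\chi(x)-\chi(y)|\ud x\ud y\leq4f(r),\quad r\leq\eps.
\end{equation}
We claim that, for $L\in\mathbb N$, $\Lambda=20L$ and small $\eps$,
\begin{equation}\label{rec}
f(r)\leq\frac{C_2}\Lambda f(\Lambda r)+C_\Lambda\eps S_{r^2},\quad r\leq\eps/\Lambda,
\end{equation}
where $C_2$ depends only on $d$.

For $|z|>R/2$ put $z_k=z+6kr\hat z$. Let $y_k$ and $w_k$ be independent random points, uniformly distributed in $B_r(z_k)$ and in $B_r(z_k+3r\hat z)$, respectively. By the definition of $\Delta$,
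\begin{align*}
|\chi(z_k)-\chi(y_k)|&\leq|\chi(w_{k-1})-\chi(w_k)|+\Delta(w_{k-1},z_k,w_k)+\Delta(w_{k-1},y_k,w_k),\\
\sum_{k=1}^L|\chi(w_{k-1})-\chi(w_k)|&=|\chi(w_0)-\chi(w_L)|+2\sum_{k=1}^{L-1}\Delta(w_0,w_k,w_{k+1}).
\end{align*}
We sum the first line over $1\leq k\leq L$, take expectations and integrate against $\phi(z)\ud z$. The map $z\mapsto z_k$ has Jacobian between $1$ and $2^{d-1}$, and its image contains $G$. So the left side is at least $2^{1-d}Lf(r)$.

Under this measure, each of $z_k$, $y_k$ and $w_k$ has density at most $3\phi$. Let $v$ be an independent point, uniform in $B_{10Lr}(z)$. It lies within $\Lambda r$ of both $w_0$ and $w_L$. Passing through $v$ and using \eqref{two}, we bound the contribution of $|\chi(w_0)-\chi(w_L)|$ by $C(d)f(\Lambda r)$. Each triple that appears inside $\Delta$ satisfies \eqref{triple}, and its joint density is at most $3|B_r|^{-2}$ times the value of $\phi$ at the middle point. At that point $\phi\leq2\eps\psi/R$. By Lemma \ref{lem:gauss}, each such term contributes at most $C_\Lambda\eps S_{r^2}$. This proves \eqref{rec}.

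Put $\eta(r)=2r\mu(r^2)$ and $K=\int_0^\eps f\eta\ud r$. The number $K$ is finite, because $f(r)\leq CP_{\gamma_{r^2}}(E)$ and $P_j(E)<\infty$. By \eqref{class}, for every $M\geq1$,
\begin{equation}\label{scal}
\int_0^{\eps/M}f(Mr)\eta(r)\ud r\leq C_0M^sK,\qquad\int_{\eps/M}^1\eta(r)\ud r\leq C(M/\eps)^s.
\end{equation}
Fix $L$ so that $C_0C_2\Lambda^{s-1}\leq1/2$. Integrating \eqref{rec} against $\eta$ and absorbing $K/2$, we find that
\[
K\leq C\eps\int_0^{\eps^2}S_t\,\mu(t)\ud t+C\eps^{-s}\int_G\phi\ud x.
\]
Finally, $\gamma_{r^2}\leq C\sum_{k\geq0}4^{-k}|B_{2^kr}|^{-1}\chi_{B_{2^kr}}$. By \eqref{scal}, the left side in the lemma is at most
\[
C\sum_{k\geq0}4^{-k}\int_0^1f(2^kr)\eta(r)\ud r\leq C\sum_{k\geq0}2^{k(s-2)}\Big(K+\eps^{-s}\int_G\phi\ud x\Big),
\]
and we conclude by \eqref{conc}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:visc}]
Fix a small $t_0>0$, and write $j=j'+j''$ with $j'=\int_0^{t_0}\gamma_t\,\mu(t)\ud t$. The kernel $j''$ corresponds to a signed measure $\nu''$ such that $\int r^d\,|\nu''|(\mathrm dr)<\infty$. In particular, $H_{j''}(\cdot,E)$ is bounded and continuous.

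In the integral defining $Q_r$ we have $\phi(y)-\phi(x)\leq(1\wedge r/\eps)\phi(y)$ and $|x|^2-|y|^2\leq r(2|y|+r)$. Hence $0\leq Q_r\leq Cr^d\big((1\wedge\eps/r)+\eps\big)A$. By \eqref{split}, \eqref{conc} and dominated convergence,
\[
\lim_{\eps\downarrow0}A^{-1}\delta P_{j''}(E)[X]=H_{j''}(p,E).
\]
By \eqref{gauss} and Lemma \ref{lem:var}, the integral $\int_0^{t_0}S_t\,\mu(t)\ud t$ is finite. Lemmas \ref{lem:gauss} and \ref{lem:absorb} then give
\[
\limsup_{\eps\downarrow0}A^{-1}\delta P_{j'}(E)[X]\leq C\int_0^{t_0}\sqrt t\,\mu(t)\ud t,
\]
with $C$ independent of $t_0$. On the other hand, by criticality,
\[
\delta P_j(E)[X]=-\lambda\int_G\dv X\ud x=(\lambda+o(1))A.
\]
Thus $\lambda\leq H_{j''}(p,E)+C\int_0^{t_0}\sqrt t\,\mu(t)\ud t$. As $t_0\downarrow0$, the last integral tends to zero, and
\[
H_{j''}(p,E)=H_{j''}(p,B_R)-2\int_{E\setminus B_R}j''(p-y)\ud y
\]
tends to $H_j(p,E)$ by \eqref{ball} and monotone convergence.
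\end{proof}

\section{Nonlocal Alexandrov Theorem}
We can now prove the two rigidity theorems. For the fractional kernel we need one result of Millot, Sire and Wang \cite[Theorem 1.4(i) of the arXiv version]{MSW}, which we state for a constant right-hand side. Let $\Omega$ be a smooth bounded open set. If a Borel set $E$ has finite fractional perimeter in $\Omega$ and satisfies \eqref{crit} for all $X\in C^1_c(\Omega;\R^d)$, then $E\cap\Omega$ coincides with an open set up to a null set.

\begin{proof}[Proof of Theorem \ref{thm:crit}]
In case (b), the hypothesis of Theorem \ref{thm:HK} holds by Proposition \ref{prop:visc}. A critical set gives equality in \eqref{HK}, so $E$ is a separated union of balls.

In case (a), we apply the result just quoted in arbitrarily large balls, and we may thus assume that $E$ is open. The fractional kernel satisfies \eqref{class} with $\mu(t)=ct^{-1-s/2}$, so (b) applies. Since the kernel is strictly decreasing, there is only one ball.
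\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:point}]
\textit{Case (a).} By Theorem \ref{thm:HK}, it suffices to prove equality in \eqref{HK}. Let $\varrho$ now be the signed distance to $\partial E$, positive in $E$, and let $E_\eps=\{\varrho>\eps\}$ for $\eps$ of either sign.

Near each boundary point, $E$ is a Lipschitz subgraph in some direction $e$. The outer normals determined by tangent balls there have $e$-component at least some $c>0$, so $e\cdot\nabla\varrho\leq-c$ almost everywhere nearby. A partition of unity gives $Y\in C_c^\infty(\R^d;\R^d)$ with $Y\cdot\nabla\varrho\leq-1$ almost everywhere near $\partial E$. For almost every small $\eps$, the set $E_\eps$ has finite perimeter and outer normal $n=-\nabla\varrho$. Moreover, $\operatorname{Per}(E_\eps)\leq\int_{E_\eps}\dv Y\ud x\leq C$. We only use such $\eps$.

Let $X$ be a smooth field with bounded derivative, such that $X\cdot\nabla\varrho\leq0$ almost everywhere near $\partial E$. By \eqref{var3},
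\[
\delta P_r(E_\eps)[X]=\int_{\partial^*E_\eps}H_r(x,E_\eps)\,X\cdot n\,\sigma(\mathrm dx).
\]
For $\eps>0$, \eqref{par} and Tonelli's theorem yield $\delta P_j(E_\eps)[X]\geq\lambda\int_{E_\eps}\dv X\ud x$. For $\eps<0$, the same argument with exterior tangent balls yields the opposite inequality. Since $P_r(E_\eps)\leq Cr^d(1\wedge r)$ and $\chi_{E_\eps}\to\chi_E$ in $L^1$, Lemma \ref{lem:var} and dominated convergence allow us to let $\eps\to0$ from both sides. We obtain $\delta P_j(E)[X]=\lambda\int_E\dv X\ud x$. This applies to $X=Y$, and to $X(x)=x+KY(x)$ with $K$ large. By linearity it holds for $X(x)=x$, which is equality in \eqref{HK}.

\smallskip
\textit{Case (b).} Let $\Gamma$ be the set of points described in (b). The function $H=H_j(\cdot,E)=\|j\|_1-2j*\chi_E$ is Lipschitz. The convolution vanishes at infinity and equals a positive constant on $\Gamma$. So $\Gamma$ is bounded, and so is $E$, up to a null set.

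Let $U$ be the open set of points that have a neighbourhood contained in $E$ up to a null set, and let $Z=E\setminus U$. Then $\partial U\subset\Gamma$ and $|Z\setminus\Gamma|=0$. Fix $e$, and define $m=m_I$ on each chord $I$ of $U$ and $m(x)=x\cdot e$ on $Z$. The function $H$ takes the same value at both ends of every chord, and $\partial_eH=0$ almost everywhere on $Z$. Hence $\int_Em\,\partial_eH\ud x=0$.

We compute this integral by \eqref{sym}, for each $r$. The pairs in $U\times U$ contribute $D_r^e(U)\geq0$. A point $x\in Z$ and a chord $J$ of $U$ contribute
\[
(m_J-x\cdot e)\big(\chi_J(x\cdot e+h)-\chi_J(x\cdot e-h)\big)\geq0,
\]
with $h$ as in \eqref{shift}. The pairs in $Z\times Z$ contribute $r^{-1}\int_{\partial B_r}|Z\cap(Z-z)|(z\cdot e)^2\,\sigma(\mathrm dz)$, which is positive for all small $r$ unless $|Z|=0$. By \eqref{zero} we conclude that $|Z|=0$ and $D^e(U)=0$. Proposition \ref{prop:rigid} completes the proof.
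\end{proof}

We close with the example announced in the introduction. It shows that the balls may interact and need not be equal.

\begin{proposition}\label{prop:ex}
There is a bounded, compactly supported kernel satisfying \eqref{zero} for which a union of three balls, not all of the same radius, has constant nonlocal mean curvature.
\end{proposition}

\begin{proof}
Let $j(x)=\alpha(1-|x|)^++\chi_{B_{30}}(x)$ and $E=B_1(0)\cup B_2(20e_1)\cup B_2(-20e_1)$. For $|x|=\rho$ put $f_\rho=\int_{B_\rho}(1-|x-y|)^+\ud y$, so that $f_1<f_2$. On the middle sphere $j*\chi_E=\alpha f_1+|B_1|+2|B_2|$. On the two outer spheres $j*\chi_E=\alpha f_2+|B_1|+|B_2|$. These values agree for $\alpha=|B_2|/(f_2-f_1)$.
\end{proof}

\end{document}
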